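\documentclass[a4paper]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
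\newtheorem{conjec}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On the Andersen--Masbaum--Ueno conjecture at a fixed level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p \geq 5$ be any prime. We prove that a mapping class of a closed surface of genus at least $2$ has a pseudo-Anosov piece if and only if some lift of a power of it to a finite cover has infinite order in the $\SO(3)$ quantum representation of level $p$. In particular, the Fibonacci theory alone detects pseudo-Anosov pieces. On the way, we show that every pseudo-Anosov mapping torus has a finite cover whose Alexander polynomial does not factor into binomials modulo any prime. It follows that every closed hyperbolic $3$-manifold has a sequence of finite covers of bounded Heegaard genus whose level $p$ Witten--Reshetikhin--Turaev invariants, at a suitable root of unity, grow exponentially in the degree.
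\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The conjecture}
Surfaces are closed, connected and oriented unless we say otherwise, and covers are connected and unbranched. For each odd $r \geq 3$, the $\SO(3)$ TQFT of \cite{BHMV} gives a projective representation $\rho_r$ of the mapping class group $\MCG(\Sigma)$ on a finite-dimensional space $V_r(\Sigma)$. We call $r$ the \emph{level}. The quantum $\SU(2)$-representation with $k = r-2$ is the tensor product of $\rho_r$ with a representation of finite image, so all statements below about orders hold for it as well. Up to a root of unity, the trace of $\rho_r(f)$ is the Witten--Reshetikhin--Turaev invariant $Z_r(T_f)$ of the mapping torus $T_f$.

On the torus these representations have finite image \cite{Gil}, and the invariants $Z_r(T_f)$ can be computed in closed form. Andersen and J{\o}rgensen \cite{AJ} complete this computation. They then ask how much of the dynamics of a pseudo-Anosov homeomorphism in higher genus can be read off from the quantum representations of its iterates.

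Say that $f$ has a \emph{pseudo-Anosov piece} if some power of $f$ preserves an essential subsurface, possibly all of $\Sigma$, and is pseudo-Anosov on it. If $f$ has no such piece, a power of $f$ is a product of commuting Dehn twists. Dehn twists have finite order under $\rho_r$, and hence so does $f$. The basic open problem is the converse \cite{AMU}.

\begin{conjec}[AMU conjecture]
\label{amu}
Let $\Sigma$ have genus at least $2$, and let $f \in \MCG(\Sigma)$ have a pseudo-Anosov piece. Then $\rho_r(f)$ has infinite order for all sufficiently large $r$.
\end{conjec}

\begin{rem}
\label{kernel}
The level has to depend on $f$. If two simple closed curves $a$ and $b$ fill $\Sigma$, then $t_a^r t_b^{-r}$ is pseudo-Anosov by Thurston's construction, and it lies in the kernel of $\rho_r$.
\end{rem}

A TQFT attaches a representation to every surface, and in particular to every finite cover of $\Sigma$. So in spite of Remark~\ref{kernel}, one can ask whether a \emph{single} theory already detects all pseudo-Anosov pieces. We show that it does, at every prime level $p \geq 5$.

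\subsection{Known results on the AMU conjecture}
The conjecture makes sense for surfaces with boundary too. It was proved for the four-holed sphere in \cite{AMU} and for the one-holed torus in \cite{San12}. Families of examples on spheres with more holes appear in \cite{EJ} and \cite{San17}, and point-pushing examples in higher genus appear in \cite{MS}. Detcherry and Kalfagianni \cite{DK} derive the conjecture from the Chen--Yang volume conjecture and obtain further examples in this way. All of these arguments are asymptotic in the level.

For closed surfaces, Detcherry \cite{Det} has recently proved the conjecture at large prime levels for the commutator subgroup of the Johnson kernel. His method is arithmetic. It rests on the integral lattices of Gilmer and Masbaum \cite{GM07} and on asymptotic faithfulness. At a fixed level, infinite image in genus at least $2$ goes back to Funar \cite{Fun} and Masbaum \cite{Mas}, but these results do not say which elements have infinite order.

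The corresponding question for the homology of finite covers was raised by McMullen. Liu \cite{Liu} proved that a mapping class with a pseudo-Anosov piece has a lift with a homological eigenvalue off the unit circle, and Hadari \cite{Had} independently treated surfaces with boundary. Such an eigenvalue does not by itself force infinite order in $\rho_r$, as Anosov maps of the torus show.

\subsection{Results of this paper}
\begin{thm}
\label{main}
Let $\Sigma$ have genus at least $2$, let $f \in \MCG(\Sigma)$ have a pseudo-Anosov piece, and let $P$ be a finite set of primes, all at least $5$. Then there are a finite cover $\tilde\Sigma \to \Sigma$ and a lift $\tilde f \in \MCG(\tilde\Sigma)$ of a power of $f$ such that $\rho_p(\tilde f)$ has infinite order for every $p \in P$. If $f$ is pseudo-Anosov, the cover can be chosen regular and $\tilde f$ can be chosen to be a lift of $f$ itself.
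\end{thm}

If $f$ has no pseudo-Anosov piece, then neither does any lift of a power of $f$. We therefore get the following characterization.

\begin{cor}
\label{classification}
Fix a prime $p \geq 5$, and let $\Sigma$ have genus at least $2$. Then $f \in \MCG(\Sigma)$ has a pseudo-Anosov piece if and only if some lift of a power of $f$ to a finite cover has infinite order under $\rho_p$.
\end{cor}

For $p = 5$ this is a statement about the Fibonacci theory, which has only two colours. It fails for $p=3$, where $V_3$ is a line, and it fails on the torus. By Remark~\ref{kernel}, covers cannot be avoided. We do not prove Conjecture~\ref{amu} itself: in Theorem~\ref{main} the surface changes, the cover depends on $P$, and the levels are prime.

Since the level is fixed, the relevant homology is homology modulo $p$, and Liu's eigenvalue may be lost under this reduction. We need a form of his theorem that holds in every characteristic. Recall that a \emph{zonotope} is a Minkowski sum of finitely many segments. For example, the Newton polytope of a product of binomials is a zonotope.

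\begin{thm}
\label{alexander}
Let $f \in \MCG(\Sigma)$ be pseudo-Anosov. Then $T_f$ has a finite regular cover $M$ with $b_1(M) \geq 3$ such that, for every prime $p$, the multivariable Alexander polynomial of $M$ is non-zero modulo $p$ and the Newton polytope of its reduction is not a zonotope.
\end{thm}

The plan of the paper is as follows. In Section~\ref{review} we use the Gilmer--Masbaum description of $\rho_p$ modulo $p$ to show that a mapping class of finite order under $\rho_p$ makes a certain sum $\sum_x u(x)$ of cyclotomic numbers rational (Proposition~\ref{rational}). The numbers $u(x)$ depend only on the action on homology.

One such condition is weak. In Section~\ref{pcovers} we observe that a cover of $p$-power degree $n$ replaces each $u(x)$ by $u(x)^n$, which gives us many power sums. Together with the non-vanishing of Dirichlet $L$-functions at $1$, they force the homological eigenvalues modulo $p$ to be almost Galois invariant (Proposition~\ref{symmetric}).

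In Section~\ref{topology} we prove Theorem~\ref{alexander} and show that it rules out this invariance on some abelian cover (Proposition~\ref{asymmetric}). Theorem~\ref{main} is proved in Section~\ref{proofs}, and Section~\ref{remarks} contains the application to quantum invariants of $3$-manifolds.

\section{Review of quantum representations at prime level}
\label{review}
\subsection{The reduction modulo $p$}
Let $p \geq 5$ be a prime and put
\begin{align*}
d = \tfrac{p-1}{2}, \qquad \zeta = \exp(2\pi i/p), \qquad \mu_p^* = \{\zeta, \zeta^2, \dots, \zeta^{p-1}\}.
\end{align*}
Different choices of the root of unity defining the theory give Galois conjugate representations, so the order of $\rho_p(f)$ does not depend on this choice.

Fix a maximal ideal containing $p$ in the ring of all algebraic integers. Reduction modulo this ideal is an isomorphism from the group of complex roots of unity of order prime to $p$ onto $\Fbar^\times$. We call the root of unity corresponding to an element of $\Fbar^\times$ its \emph{complex lift}.

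The following theorem collects the results we need from \cite{GM07}, \cite{GM14} and \cite{GM17}, in the case of trivial boundary colour.

\begin{thm}[Gilmer--Masbaum]
\label{gm}
Let $S$ be a surface of genus $g \geq 3$.
\begin{enumerate}
\item The space $V_p(S)$ contains a free $\bbZ[\zeta]$-lattice of full rank on which $\rho_p(\phi)$ is given by an invertible matrix $U(\phi)$. The map $\phi \mapsto U(\phi)$ is well defined and multiplicative up to powers of $\zeta$.
\item The reduction of this lattice modulo $1-\zeta$ is a representation of $\MCG(S)$ over $\bbF_p$. Its composition factors depend only on the action on $H_1(S;\bbF_p)$. Over $\Fbar$ they are the restrictions to $\Sp(2g,\bbF_p)$ of rational representations of $\Sp(2g,\Fbar)$, and the sum of the formal characters of these representations is
\begin{align*}
\Theta(z_1,\dots,z_g) = \sum_{0 \leq a_1,\dots,a_g \leq d-1} \nu(a_1,\dots,a_g) \prod_{i=1}^g \, \sum_{b=0}^{d-1-a_i} z_i^{\,d-1-a_i-2b}.
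\end{align*}
Here $\nu(a_1,\dots,a_g)$ is the dimension of the level $p$ space of a sphere with $g$ points coloured $2a_1,\dots,2a_g$.
\end{enumerate}
\end{thm}

In \cite{GM17} the character is written as a sum over the small admissible colourings of a lollipop tree, with stick colours $2a_i$ and loop colours $a_i+b_i$. We have collected the colourings with given $a_i$. The sum can be put in a form that is more convenient for us. Write
\begin{align*}
s_n(z) = z^n + z^{n-2} + \dots + z^{-n}, \qquad c_a(x) = x^a + x^{a-1} + \dots + x^{-a}.
\end{align*}

\begin{lem}
\label{character}
We have
\begin{align*}
\Theta(z_1,\dots,z_g) = \frac{1}{2p} \sum_{x \in \mu_p^*} (2-x-x^{-1}) \prod_{i=1}^g \frac{c_d(z_i)}{z_i+z_i^{-1}-x-x^{-1}}.
\end{align*}
\end{lem}
\begin{proof}
The Verlinde formula in genus $0$ reads
\begin{align*}
\nu(a_1,\dots,a_g) = \frac{1}{2p} \sum_{x \in \mu_p^*} (2-x-x^{-1}) \prod_{i=1}^g c_{a_i}(x).
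\end{align*}
With the conventions $s_{-1} = 0$ and $c_{-1} = -1$, we have $(z+z^{-1})s_n(z) = s_{n+1}(z) + s_{n-1}(z)$ and $(x+x^{-1})c_a(x) = c_{a+1}(x) + c_{a-1}(x)$ for all $n,a \geq 0$. The following sum therefore telescopes:
\begin{align*}
(z+z^{-1}-x-x^{-1}) \sum_{a=0}^{d-1} s_{d-1-a}(z)c_a(x) = s_d(z) + s_{d-1}(z) - c_d(x) = c_d(z) - c_d(x).
\end{align*}
As $c_d(x) = 0$ for $x \in \mu_p^*$, the lemma follows.
\end{proof}

\subsection{A necessary condition for finite order}
Let $\phi$ be a mapping class of a surface $S$ of genus $g$, and let $z_1^{\pm 1},\dots,z_g^{\pm 1}$ be the complex lifts of its eigenvalues on $H_1(S;\bbF_p)$. For $x \in \mu_p^*$ put
\begin{align}
\label{udef}
u_\phi(x) = \frac{2-x-x^{-1}}{\prod_{i=1}^g (z_i+z_i^{-1}-x-x^{-1})}.
\end{align}
The denominator does not vanish, because the $z_i$ have order prime to $p$. So $u_\phi(x)$ is a non-zero real number, and $u_\phi(x) = u_\phi(x^{-1})$.

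\begin{prop}
\label{rational}
If $g \geq 3$ and $\rho_p(\phi)$ has finite order, then $\sum_{x \in \mu_p^*} u_\phi(x)$ is rational.
\end{prop}
\begin{proof}
The group $\MCG(S)$ is perfect, so $\det U(\phi)$ is a power of $\zeta$. Some power of $U(\phi)$ is a scalar, and this scalar is then a root of unity. Hence all eigenvalues of $U(\phi)$ are roots of unity.

Write each eigenvalue as $e'e''$, where $e'$ has order prime to $p$ and $e''$ has $p$-power order. The multiset of eigenvalues is stable under $\Gal(\overline{\bbQ}/\bbQ(\zeta))$, and so is the multiset of the $e'$. The sum of the $e'$ thus lies both in $\bbQ(\zeta)$ and in a cyclotomic field of conductor prime to $p$. It is therefore rational. On the other hand, $e'$ is the complex lift of the reduction of $e'e''$. By Theorem~\ref{gm}, the sum of the $e'$ equals $\Theta(z_1,\dots,z_g)$.

By Lemma~\ref{character}, it remains to show that $\prod_i c_d(z_i)$ is a non-zero rational number. We have $c_d(1) = p$, and for $z \neq 1$,
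\begin{align*}
c_d(z)^2 = \frac{z^p+z^{-p}-2}{z+z^{-1}-2}.
\end{align*}
The multiset $\{z_i^{\pm 1}\}$ is stable under $z \mapsto z^p$, since the characteristic polynomial has coefficients in $\bbF_p$. So the product of the $c_d(z_i)^2$ over all $i$ with $z_i \neq 1$ equals $1$, and $\prod_i c_d(z_i)$ is a power of $p$ up to sign.
\end{proof}

\section{Covers of $p$-power degree}
\label{pcovers}
\subsection{Power sums}
The next lemma is a version of Murasugi's congruence for the Alexander polynomials of periodic knots \cite{Mur}.

\begin{lem}
\label{powers}
Let $\tilde S \to S$ be a regular cover whose deck group $G$ is a $p$-group of order $n$. Let $\tilde\phi$ be a lift of a homeomorphism $\phi$ of $S$, and assume that $\tilde\phi$ commutes with $G$. Then $u_{\tilde\phi}(x) = u_\phi(x)^n$ for all $x \in \mu_p^*$.
\end{lem}
\begin{proof}
The singular chain complex $C = C_*(\tilde S;\bbF_p)$ consists of free $\bbF_p[G]$-modules. The augmentation ideal $J$ of $\bbF_p[G]$ is nilpotent, so the subcomplexes $J^iC$ form a finite filtration of $C$. As $\tilde\phi$ commutes with $G$, it preserves this filtration and acts as $1 \otimes \phi_*$ on
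\begin{align*}
J^iC/J^{i+1}C \cong (J^i/J^{i+1}) \otimes C_*(S;\bbF_p).
\end{align*}
The dimensions of the spaces $J^i/J^{i+1}$ add up to $n$. The alternating product of the characteristic polynomials on homology is multiplicative in short exact sequences of complexes. Hence
\begin{align*}
\frac{\det(X - \tilde\phi_* \mid H_1(\tilde S;\bbF_p))}{(X-1)^2} = \left( \frac{\det(X - \phi_* \mid H_1(S;\bbF_p))}{(X-1)^2} \right)^{n}.
\end{align*}
So the eigenvalues of $\tilde\phi$ are those of $\phi$, each repeated $n$ times, with $2(n-1)$ copies of $1$ removed. Now compare with \eqref{udef}.
\end{proof}

\subsection{Galois symmetry of the spectrum}
Let a finitely generated abelian group $H$, written multiplicatively, act on a surface $S$ by orientation-preserving homeomorphisms. The \emph{spectrum} $\calE_p(S)$ is the multiset of characters $H \to \Fbar^\times$ occurring in a composition series of $H_1(S;\Fbar)$. Let $m$ be the least common multiple of their orders, which is prime to $p$. We call the spectrum \emph{symmetric} if it is invariant under
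\begin{align*}
\eta \mapsto \eta^{c^d}
\end{align*}
for every integer $c$ prime to $m$.

\begin{prop}
\label{symmetric}
Assume that there are $p-1$ distinct odd positive integers $n$ such that
\begin{align*}
\sum_{x \in \mu_p^*} u_h(x)^n \in \bbQ \quad \text{for all } h \in H.
\end{align*}
Then $\calE_p(S)$ is symmetric.
\end{prop}
\begin{proof}
Replace the characters in the spectrum by their complex lifts, and replace $H$ by its quotient by their common kernel. The numbers $u_h(x)$ are defined on this quotient, which is a finite group of exponent $m$. For $c \in (\bbZ/m)^\times$ and $a \in (\bbZ/p)^\times$, let $\sigma_{c,a}$ be the automorphism of the $mp$-th cyclotomic field that raises $m$-th roots of unity to the power $c$ and $p$-th roots of unity to the power $a$. Then
\begin{align}
\label{galois}
\sigma_{c,a}(u_h(x)) = u_{h^c}(x^a).
\end{align}
The group $(\bbZ/p)^\times/\{\pm 1\}$ is cyclic of order $d \geq 2$. Choose a faithful character $\omega$ of it, regarded as an even Dirichlet character modulo $p$, and put
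\begin{align*}
F(h) = \sum_{a=1}^{p-1} \overline{\omega(a)} \log \abs{u_h(\zeta^a)}.
\end{align*}
We first show that
\begin{align}
\label{Finvariant}
F(h^{c^d}) = F(h) \quad \text{for all } h \in H \text{ and } c \in (\bbZ/m)^\times.
\end{align}
Fix $h$ and consider the $d$ numbers $\abs{u_h(\zeta^a)}$, $1 \leq a \leq d$.

\emph{Case 1}. Two of these numbers are equal. Then $u_h(x^e)^2 = u_h(x)^2$ for some $x \in \mu_p^*$ and some unit $e \not\equiv \pm 1 \pmod p$. By \eqref{galois}, we get $u_{h^c}(x^e)^2 = u_{h^c}(x)^2$ for all $x$ and all $c$. It follows that $F(h^c) = \omega(e)F(h^c)$. Since $\omega(e) \neq 1$, we have $F(h^c) = 0$ for all $c$, and \eqref{Finvariant} holds for $h$.

\emph{Case 2}. These numbers are distinct. By \eqref{galois}, the same is true with $h^c$ in place of $h$. Consider the function
\begin{align*}
y \mapsto \sum_{a=1}^d \sgn(u_h(\zeta^a)) \, \abs{u_h(\zeta^a)}^y - \sum_{a=1}^d \sgn(u_{h^c}(\zeta^a)) \, \abs{u_{h^c}(\zeta^a)}^y
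\end{align*}
of a real variable $y$. Applying $\sigma_{c,1}$ to the rational power sums in the hypothesis, we see that it has at least $p-1 = 2d$ zeros. By Rolle's theorem, a non-trivial real linear combination of at most $2d$ distinct exponentials has at most $2d-1$ real zeros. So all terms cancel in pairs, and in particular $u_{h^c}(\zeta) = u_h(\zeta^e)$ for some unit $e$ modulo $p$. Using \eqref{galois} repeatedly, we find that $u_{h^{c^j}}(x) = u_h(x^{e^j})$ for all $x$ and all $j \geq 1$. As $e^d \equiv \pm 1 \pmod p$, this gives $u_{h^{c^d}} = u_h$, and \eqref{Finvariant} holds again.

Next we express $F$ in terms of the function $T(h) = \sum_{\eta \in \calE_p(S)} \eta(h)$, which is real because eigenvalues come in inverse pairs. We have $\abs{z+z^{-1}-x-x^{-1}} = \abs{1-zx}\,\abs{1-z^{-1}x}$ for $\abs{x} = 1$, and $-\log\abs{1-w} = \sum_{k \geq 1} \re(w^k)/k$ for $\abs{w} = 1$, $w \neq 1$. Therefore
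\begin{align*}
\log\abs{u_h(x)} = \sum_{k \geq 1} \frac{(T(h^k)-2)\re(x^k)}{k}, \qquad F(h) = \Big(\sum_{a=1}^{p-1} \overline{\omega(a)}\zeta^a\Big) \sum_{k \geq 1} \frac{\omega(k)(T(h^k)-2)}{k}.
\end{align*}
The Gauss sum in front is non-zero. Fix $c$ and put $\delta(h) = T(h^{c^d}) - T(h)$. Then \eqref{Finvariant} says that
\begin{align}
\label{dirichlet}
\sum_{k \geq 1} \frac{\omega(k)\delta(h^k)}{k} = 0 \quad \text{for all } h \in H.
\end{align}

Suppose that $\delta \neq 0$, and choose $h$ of least order $q$ with $\delta(h) \neq 0$. Then $\delta(h^k) = 0$ unless $k$ is prime to $q$. We can thus write $\delta(h^k) = \sum_\psi b_\psi \psi(k)$, where $\psi$ runs over the Dirichlet characters modulo $q$. Applying \eqref{dirichlet} to $h^j$, with $j$ prime to $q$, gives
\begin{align*}
\sum_\psi b_\psi \, \psi(j) \, L(1,\omega\psi) = 0.
\end{align*}
Hence $b_\psi L(1,\omega\psi) = 0$ for every $\psi$. Since $p \nmid q$, the character $\omega\psi$ modulo $pq$ is non-principal, and $L(1,\omega\psi) \neq 0$ by Dirichlet's theorem. So all $b_\psi$ vanish, which is a contradiction.

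We have shown that $\sum_\eta \eta^{c^d} = \sum_\eta \eta$. The proposition follows from the linear independence of characters.
\end{proof}

\begin{rem}
The use of $L(1,\omega\psi) \neq 0$ is the classical argument for the independence of cyclotomic units; compare \cite{Bass}. It needs a non-trivial even character modulo $p$, which exists exactly when $p \geq 5$.
\end{rem}

\section{The Alexander polynomial modulo $p$}
\label{topology}
In this section, $f$ is a pseudo-Anosov homeomorphism of a surface $\Sigma$ of genus $g$. The mapping torus $T_f$ is then hyperbolic.

\subsection{The Thurston norm}
For a closed hyperbolic $3$-manifold $M$, let $\norm{\cdot}$ be the Thurston norm on $H^1(M;\bbR)$, and let $B(M) \subseteq H_1(M;\bbR)$ be the dual unit ball. We use the following standard facts.
\begin{enumerate}
\item[(T1)] The ball $B(M)$ is a centrally symmetric polytope whose vertices are integral classes \cite{Thu}.
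\item[(T2)] If $\pi : M' \to M$ is a cover of degree $n$, then $\norm{\pi^*\psi} = n\norm{\psi}$ for all $\psi$ \cite[Cor.~6.13]{Gab}. Equivalently, $\pi_*B(M') = nB(M)$.
\item[(T3)] A fibered class $\psi$ has norm $-\chi(\text{fiber})$ and attains its maximum on $B(M)$ at a single vertex $v$. The integral classes with this property for the same vertex $v$ are all fibered, and they span an open cone, the \emph{fibered cone} of $\psi$ \cite{Thu}. The dual cone, which is spanned by $v - B(M)$, is the closed cone spanned by the classes of the periodic orbits of the pseudo-Anosov suspension flow \cite{Fri}.
\end{enumerate}

We also need the first half of Liu's argument, which is based on the work of Agol and Wise. See Problem~1.5 of \cite{Liu} and its solution there.

\begin{thm}[Liu]
\label{liu}
For every $n$, there is a finite regular cover $M_1 \to T_f$ with deck group $\Gamma$ such that the closed cone in $H_1(M_1;\bbR)$ spanned by the periodic orbits of the lifted suspension flow has at least $n$ $\Gamma$-orbits of extreme rays.
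\end{thm}

The count in the next proof is modelled on Liu's criterion for the Mahler measure of the Alexander polynomial. We apply it to the Thurston norm, which makes it independent of any field of coefficients.

\begin{prop}
\label{nonzonotope}
If $n > 4g-4$ in Theorem~\ref{liu}, then $B(M_1)$ is not a zonotope.
\end{prop}
\begin{proof}
Let $\psi_1 \in H^1(M_1;\bbZ)$ be the pullback of the fibration class of $T_f$. It is $\Gamma$-invariant and has norm $\abs{\Gamma}(2g-2)$. Let $v$ be the vertex given by (T3), which is fixed by $\Gamma$. By (T3), the extreme rays in Theorem~\ref{liu} correspond $\Gamma$-equivariantly to the edges of $B(M_1)$ at $v$. For such an edge $\epsilon$, let $w(\epsilon) > 0$ be the difference between the values of $\psi_1$ at its endpoints, and let $\Gamma_\epsilon$ be its stabilizer.

We claim that $w(\epsilon) \geq \abs{\Gamma_\epsilon}$. Choose a real cohomology class whose maximum on $B(M_1)$ is attained exactly on $\epsilon$. After averaging, we may assume that it is $\Gamma_\epsilon$-invariant, and hence pulled back under $\pi : M_1 \to M_1/\Gamma_\epsilon$. It follows that $\pi_*(\epsilon)$ is a face of
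\begin{align*}
\pi_*B(M_1) = \abs{\Gamma_\epsilon} \, B(M_1/\Gamma_\epsilon).
\end{align*}
By (T1), the endpoints of this face are $\abs{\Gamma_\epsilon}$ times integral classes. As $\psi_1$ is pulled back from an integral class on $M_1/\Gamma_\epsilon$, the positive number $w(\epsilon)$ is a multiple of $\abs{\Gamma_\epsilon}$. This proves the claim. Summing over $n$ orbits of edges, we obtain
\begin{align*}
\sum_\epsilon w(\epsilon) \geq n\abs{\Gamma}.
\end{align*}

Suppose that $B(M_1)$ is a Minkowski sum of segments, which we may take to be pairwise non-parallel. Every edge is then a translate of one of these segments. Distinct edges at $v$ are not parallel, so they correspond to distinct segments. Hence $\sum_\epsilon w(\epsilon)$ is at most the width of $B(M_1)$ in the direction $\psi_1$, which is $2\norm{\psi_1} = \abs{\Gamma}(4g-4)$. This contradicts $n > 4g-4$.
\end{proof}

\subsection{The Newton polytope}
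Let $M$ be a closed oriented hyperbolic $3$-manifold with $b_1(M) \geq 2$, and let $H$ be $H_1(M;\bbZ)$ modulo torsion. The Alexander polynomial $\Delta \in \bbZ[H]$ is defined up to multiplication by $\pm H$. It has the following properties; see \cite{McM}, \cite{Tur} and \cite[Sect.~2]{Liu}.
\begin{enumerate}
\item[(A1)] Up to multiplication by $\pm H$, it is invariant under $h \mapsto h^{-1}$.
\item[(A2)] The width of its Newton polytope in the direction $\psi$ is at most $\norm{\psi}$.
\item[(A3)] Let $\psi$ be a primitive fibered class with fiber $S$. Put $D = -\chi(S)$, and write $H = \langle t \rangle \times H_0$ with $H_0 = \ker\psi$ and $\psi(t) = 1$. Then we can normalize $\Delta = \sum_{i=0}^D a_it^i$ with $a_i \in \bbZ[H_0]$ and $a_0,a_D \in \pm H_0$. For every field $K$ and every non-trivial character $\xi : H_0 \to K^\times$, the polynomial $\sum_i \xi(a_i)t^i$ is a constant multiple of the characteristic polynomial of $t$ on the twisted homology group $H_1(S;\xi)$.
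\end{enumerate}
Property (A3) comes from the identification of $\Delta$ with the Reidemeister torsion, computed from the fibration.

We also use Agol's virtual fibering theorem, in the following form \cite{Ago08}, \cite{Ago13}, \cite{FK}.

\begin{thm}[Agol]
\label{agol}
Every non-zero integral class in the first cohomology of a closed hyperbolic $3$-manifold pulls back, in some finite cover, to a class in the closure of a fibered cone.
\end{thm}

The idea of using this theorem to recover the Thurston norm from Alexander polynomials is due to Friedl and Vidussi \cite{FV}.

\begin{proof}[Proof of Theorem~\ref{alexander}]
Let $M_1$ be as in Proposition~\ref{nonzonotope}. For each vertex of $B(M_1)$, choose an integral class whose maximum on $B(M_1)$ is attained only at that vertex. The conclusion of Theorem~\ref{agol} persists in further covers. So there is a finite cover $\pi : M \to M_1$, regular over $T_f$, in which each of the chosen classes pulls back to the closure of a fibered cone. Centrally symmetric polytopes of dimension at most $2$ are zonotopes, so $b_1(M) \geq b_1(M_1) \geq 3$.

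Let $p$ be a prime. By (A3), the Alexander polynomial of $M$ is non-zero modulo $p$. By (A1), the Newton polytope of its reduction is centrally symmetric. Let $\Pi$ be this polytope, translated to have centre $0$ and then dilated by $2$. The maximum of a class $\psi$ on $\Pi$ is the width of the Newton polytope of the reduction in the direction $\psi$. By (A2) we get $\Pi \subseteq B(M)$. By (A3), the maximum of $\psi$ on $\Pi$ equals $\norm{\psi}$ when $\psi$ is fibered. By homogeneity and continuity, the same holds on the closure of every fibered cone.

It follows from (T2) that $\pi_*\Pi \subseteq \deg(\pi)B(M_1)$, and that each chosen class has the same maximum on these two polytopes. Hence $\pi_*\Pi$ contains every vertex of $\deg(\pi)B(M_1)$, and the two polytopes are equal. A linear image of a zonotope is a zonotope, so $\Pi$ is not a zonotope.
\end{proof}

\subsection{The spectra of abelian covers}
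\label{abelian}
Fix $M$ as in Theorem~\ref{alexander}, with the fibration lifted from $T_f$. Let $S$ be a connected fiber, and use the notation $H = \langle t \rangle \times H_0$, $\Delta$ and $D$ of (A3). Let $b \geq 2$ be the rank of $H_0$.

The cover of $M$ with deck group $H$ is $\hat S \times \bbR$, where $\hat S \to S$ has deck group $H_0$ and the lines $\{y\} \times \bbR$ are the orbits of the lifted flow. Thus $H$ acts on $\hat S$, by lifts of powers of $f$. For $N \geq 1$ put
\begin{align*}
S_N = \hat S/H_0^N,
\end{align*}
where $H_0^N$ is the subgroup of $N$-th powers. This is a cover of $S$ with deck group $(\bbZ/N)^b$, and $H$ acts on it. Since $M \to T_f$ is regular, $\pi_1(S_N)$ is normal in $\pi_1(T_f)$. Hence $S_N \to \Sigma$ is a regular cover to which $f$ lifts.

If $N$ is prime to $p$, then $H_1(S_N;\Fbar)$ is the direct sum of the spaces $H_1(S;\xi)$, where $\xi$ runs over the characters $H_0/H_0^N \to \Fbar^\times$. This has two consequences.
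\begin{enumerate}
\item[(E1)] If $\ell$ divides $N$, then $\calE_p(S_\ell)$ consists of those members of $\calE_p(S_N)$ that are trivial on $H_0^\ell$. So if $\calE_p(S_N)$ is symmetric, then so is $\calE_p(S_\ell)$.
\item[(E2)] Regard the reduction $\bar\Delta$ of $\Delta$ as a function on the torus $\Hom(H,\Fbar^\times)$. If $\xi$ is a non-trivial character of $H_0/H_0^N$, then by (A3) the members of $\calE_p(S_N)$ restricting to $\xi$ are exactly the zeros of $\bar\Delta$ restricting to $\xi$. There are at most $D$ of them.
\end{enumerate}

\begin{prop}
\label{asymmetric}
For every prime $p \geq 5$ there is a prime $\ell \neq p$ such that $\calE_p(S_\ell)$ is not symmetric.
\end{prop}
\begin{proof}
Suppose that $\calE_p(S_\ell)$ is symmetric for all primes $\ell \neq p$. The Newton polytope of a product is the Minkowski sum of those of its factors. By Theorem~\ref{alexander}, the polynomial $\bar\Delta \in \Fbar[H]$ therefore has an irreducible factor $Q$ whose support does not lie on a line. Let $L \subseteq H$ be the subgroup generated by the ratios of elements of this support. It has rank at least $2$. Choose a prime $s$ that is larger than $p$, than $dD+1$, and than the order of the torsion subgroup of $H/L$. Put $e = s^d$.

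Let $\eta$ be a zero of $\bar\Delta$ whose restriction $\xi$ to $H_0$ has prime order $\ell > s$. We claim that
\begin{align}
\label{powerzero}
\bar\Delta(\eta^e) = 0.
\end{align}
By (E2), $\eta$ belongs to $\calE_p(S_\ell)$. Let $m$ be the least common multiple of the orders of the members of this spectrum.

Assume first that $s$ divides the order of $\eta$. The integers $c$ prime to $m$ with $c \equiv 1 \pmod \ell$ represent all non-zero classes modulo $s$. For these $c$, the characters $\eta^{c^d}$ lie in the spectrum and restrict to $\xi$, and at least $(s-1)/d > D$ of them are distinct. This contradicts (E2).

So $s$ is prime to the order of $\eta$, and we can find $c$ prime to $m$ and congruent to $s$ modulo that order. Then $\eta^e = \eta^{c^d}$ lies in the spectrum. Its restriction $\xi^e$ is non-trivial, so \eqref{powerzero} follows from (E2).

The extreme coefficients of $\bar\Delta$ as a polynomial in $t$ are units of $\Fbar[H_0]$, so the same holds for $Q$. In particular $Q$ has positive degree in $t$, and restriction to $H_0$ is a finite surjective map from the irreducible hypersurface $\{Q = 0\}$ onto $\Hom(H_0,\Fbar^\times)$. The characters of prime order greater than $s$ are Zariski dense in the latter torus, so their preimages are dense in the hypersurface. By \eqref{powerzero}, $Q$ divides the Laurent polynomial
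\begin{align*}
\bar\Delta_e(\eta) = \bar\Delta(\eta^e),
\end{align*}
which has degree $eD$ in $t$.

We conclude with a degree count of the kind used in proofs of the Manin--Mumford conjecture \cite{Hin}. If $\theta$ is a character of $H$ with $\theta^e = 1$, then $\bar\Delta_e$ is invariant under translation by $\theta$. So it is divisible by the irreducible polynomial $Q_\theta(\eta) = Q(\theta\eta)$. All the $Q_\theta$ have the same support, and two of them are associates only if the corresponding characters agree on $L$. Since $e$ is prime to the torsion of $H/L$, the map $L/L^e \to H/H^e$ is injective. Since $e$ is also prime to $p$, the characters $\theta$ have at least $e^2$ different restrictions to $L$. Comparing degrees in $t$ gives $e^2 \leq eD$. This is impossible, because $e \geq s > D$.
\end{proof}

\section{Proof of the main theorem}
\label{proofs}
Given a finite cover, the lifts of the powers of a homeomorphism $f$ form a group which is an extension of an infinite subgroup of $\langle f \rangle$ by the finite deck group. Hence, if one lift of a non-zero power of $f$ has finite order under $\rho_p$, then all lifts of all powers do. We use this without further comment.

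\subsection{The pseudo-Anosov case}
Let $f$ be pseudo-Anosov, and let the covers $S_N \to \Sigma$ be as in Section~\ref{abelian}. They do not depend on $p$. For each prime $p \geq 5$, let $\ell_p$ be a prime given by Proposition~\ref{asymmetric}.

\begin{thm}
\label{tower}
Let $p \geq 5$ be a prime, and let $N$ be a multiple of $\ell_p$ that is prime to $p$. Then the lifts of $f$ to $S_{Np^j}$ have infinite order under $\rho_p$ for all but at most $p-2$ values of $j \geq 0$.
\end{thm}
\begin{proof}
Suppose that the lifts of $f$ to $S_{Np^j}$ have finite order under $\rho_p$. Then so does every $h \in H$ acting on $S_{Np^j}$. This surface has genus at least $3$. It covers $S_N$ with a deck group of order $p^{jb}$, which commutes with $H$. By Proposition~\ref{rational} and Lemma~\ref{powers},
\begin{align*}
\sum_{x \in \mu_p^*} u_h(x)^{p^{jb}} \in \bbQ \quad \text{for all } h \in H,
\end{align*}
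where $u_h$ refers to the action on $S_N$. If this happened for $p-1$ values of $j$, then $\calE_p(S_N)$ would be symmetric by Proposition~\ref{symmetric}. By (E1), so would $\calE_p(S_{\ell_p})$, contrary to the choice of $\ell_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} when $f$ is pseudo-Anosov]
Choose an integer $J > \sum_{p \in P}(p-2)$. For a tuple $(j_p) \in \{0,\dots,J-1\}^P$, consider the cover $S_N$ with
\begin{align*}
N = \prod_{p \in P} \ell_p \, p^{j_p}.
\end{align*}
Fix $p \in P$ and all coordinates other than $j_p$. The prime-to-$p$ part of $N$ is then fixed and divisible by $\ell_p$. By Theorem~\ref{tower}, the lifts of $f$ have finite order under $\rho_p$ for at most $p-2$ values of $j_p$. So at most $\sum_{p \in P}(p-2)J^{\abs{P}-1} < J^{\abs{P}}$ tuples fail for some $p \in P$. Any other tuple gives the required cover.
\end{proof}

\subsection{The reducible case}
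For a compact surface $F$, let $F^\bullet$ be the closed surface obtained by capping off its boundary components with discs.

\begin{proof}[Proof of Theorem~\ref{main} in general]
After replacing $f$ by a power, we may assume that it preserves a connected essential proper subsurface $F$, is pseudo-Anosov on $F$, and fixes a base point in $F$.

By residual finiteness, $F$ has a finite characteristic cover $F_1$ in which every boundary component is covered with degree at least $3$. The lifted invariant foliations then have at least three prongs at every puncture. So a lift of $f$ induces a pseudo-Anosov mapping class of $F_1^\bullet$. Apply the pseudo-Anosov case to this mapping class, and remove the preimages of the capping discs from the resulting cover. We obtain a finite cover $\tilde F \to F$ such that the lifts of non-zero powers of $f$ induce mapping classes of $\tilde F^\bullet$ of infinite order under $\rho_p$, for all $p \in P$.

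Finitely generated subgroups of surface groups are separable \cite{Sco}, and $\pi_1(\tilde F)$ has finite index in $\pi_1(F)$. So there is a finite cover $\tilde\Sigma \to \Sigma$ with $\pi_1(\tilde\Sigma) \cap \pi_1(F) = \pi_1(\tilde F)$. In other words, $\tilde F$ is the component of the preimage of $F$ that contains the base point. Some power of $f$ preserves the subgroup $\pi_1(\tilde\Sigma)$. Its lift $\tilde f$ fixing the base point preserves $\tilde F$.

Decompose $V_p(\tilde\Sigma)$ according to the colours of the curves of $\partial\tilde F$, using the factorization property of the TQFT \cite{BHMV}. The summand in which all these colours are $0$ is $V_p(\tilde F^\bullet) \otimes W$. Here $W \neq 0$ is the space of the capped-off complement of $\tilde F$. The map $\rho_p(\tilde f)$ preserves this summand and acts on it as a tensor product. It has infinite projective order on the first factor, and hence on $V_p(\tilde\Sigma)$.
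\end{proof}

\section{Further remarks}
\label{remarks}
\subsection{Quantum invariants of finite covers}
For a torus bundle, the sequence $Z_p(T_{\phi^n})$ is bounded for every choice of the root of unity. The same is true for any surface bundle if the root of unity is chosen so that the theory is unitary. At the other roots, Theorem~\ref{main} shows that hyperbolic pieces always produce growth.

\begin{cor}
\label{growth}
Let $M$ be a closed oriented irreducible $3$-manifold with positive simplicial volume, for instance a hyperbolic one, and let $p \geq 5$ be a prime. Then $M$ has a finite cover $T_\phi$ such that, for a suitable choice of the root of unity defining the level $p$ theory,
\begin{align*}
\limsup_{n \to \infty} \abs{Z_p(T_{\phi^n})}^{1/n} > 1.
\end{align*}
\end{cor}
\begin{proof}
By \cite{Ago13} and \cite{PW}, the manifold $M$ is finitely covered by a mapping torus. Since the simplicial volume is positive, the fiber has genus at least $2$ and the monodromy has a pseudo-Anosov piece. By Theorem~\ref{main}, there is a further finite cover $T_\phi$, with fiber of genus at least $3$, such that $U(\phi)$ has infinite order.

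One Galois conjugate of $\rho_p$ is unitary, so $U(\phi)$ is diagonalizable. It therefore has an eigenvalue that is not a root of unity. This eigenvalue is a non-zero algebraic integer, so by Kronecker's theorem some Galois conjugate of $U(\phi)$ has spectral radius greater than $1$. For the corresponding root of unity, the upper limit in the statement equals this spectral radius.
\end{proof}

The manifolds $T_{\phi^n}$ all have the same fiber, so their Heegaard genera are bounded. For $p = 5$, the growth occurs in the Lee--Yang theory, the non-unitary conjugate of the Fibonacci theory.

\subsection{Other levels}
The proof uses the primality of the level through Theorem~\ref{gm}, which says that the eigenvalues of $\rho_p$ modulo $p$ are determined by the action on homology. We know of no such description at a general composite level. We do not know whether Corollary~\ref{classification} holds at every level at which the representations have infinite image, or whether one cover can serve for all primes $p \geq 5$ at once. The argument also gives no relation between the growth rate in Corollary~\ref{growth} and the volume or the stretch factor.

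\end{document}
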